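\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\calc}{\mathcal C}
\newcommand{\cald}{\mathcal D}
\newcommand{\calh}{\mathcal H}
\newcommand{\calz}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\pf}{\noindent\underbar{Proof}. }
\newcommand{\epf}{$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf FINITE QUANTUM ANALOGUES OF $SL(m)$\\
AND HAAGERUP CATEGORIES OF ARBITRARY RANK}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a fusion category for each simply laced root system and each odd positive integer, as the representation category of the quantum groupoid preserving certain multilinear forms. Its Grothendieck ring is a Yokonuma--Hecke ring with its standard basis. The Fibonacci and Haagerup--Izumi categories are the members of rank one.
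\end{abstract}

\section{Introduction}

Bichon and Dubois-Violette \cite{BDV} attach to a preregular $m$-linear form the largest quantum group that preserves it. Bilinear forms lead in this way to quantum analogues of $SL(2)$, and one hope expressed in \cite{BDV} was to reach those of $SL(m)$. The two examples worked out there give something else, and the authors ask which forms can be handled by diagrammatic methods. Behind this lies a basic problem of the subject: to find tensors whose quantum symmetries are semisimple, computable and new.

We construct such tensors for $SL(m)$, and more generally for every simply laced root system. They are multilinear forms on the space of edges of a quiver, so that the universal object preserving them is a weak Hopf algebra, that is, a quantum groupoid. It turns out to be \textsl{finite-dimensional}, and it resembles a Chevalley group over a field with $q$ elements, where $q$ is a real quadratic unit.

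Let $(W,S)$ be a Coxeter system of finite rank $r\geq1$ with $m_{st}\in\{2,3\}$ for $s\neq t$. Let $Q$ be its root lattice, with simple roots $\alpha_s$. For an odd integer $n\geq 1$ put
\[
K=\mathbb Z/n,\quad T=K\otimes Q,\quad N=T\rtimes W,\quad d=\frac{n+\sqrt{n^2+4}}2,\quad q=d^2,
\]
and extend the length function to $N$ by $\ell(aw)=\ell(w)$.

\begin{theorem}\label{main}
There is a semisimple rigid $\mathbb C$-linear monoidal category $\calc(W,n)$ whose simple objects $V_x$ are indexed by $x\in N$, with unit $V_1$, such that $V_x\otimes V_a\cong V_{xa}$ for $a\in T$ and, for $s\in S$,
\begin{equation}\label{rules}
V_x\otimes V_s\cong
\begin{cases}
V_{xs}&\text{if }\ell(xs)>\ell(x),\\
V_{xs}\oplus\bigoplus_{k\in K}V_{x(k\alpha_s)}&\text{if }\ell(xs)<\ell(x).
\end{cases}
\end{equation}
For $n=1,3,5$ it can be chosen unitary. When $W$ is finite, with degrees $e_1,\dots,e_r$, the following holds.
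\begin{enumerate}
\item[(i)] $\calc(W,n)$ is a pseudo-unitary fusion category of dimension $d^{-r}\prod_i(q^{e_i}-1)$. It is the comodule category of a weak Hopf algebra defined by the invariance of finitely many tensors of degree at most $6$.
\item[(ii)] If $W$ is irreducible, $(r,n)\neq(1,1)$ and $n$ is prime to the determinant of the Cartan matrix, then the Drinfeld center of $\calc(W,n)$ is a modular category with no nontrivial proper fusion subcategory.
\item[(iii)] If $W$ is irreducible and has more than $30$ roots, then $\calc(W,n)$ is not Morita equivalent to a quadratic category.
\end{enumerate}
\end{theorem}

A fusion category is \textsl{quadratic} if its invertible objects act transitively on the other simple objects. To our knowledge, the fusion categories found so far outside the theories of finite groups and of quantum groups at roots of unity all derive from quadratic categories or from the extended Haagerup subfactor \cite{BMPS}. The basic quadratic example comes from the Haagerup subfactor \cite{AH}, and is the case $r=1$, $n=3$ of (\ref{rules}). Izumi \cite{Izu} and Evans and Gannon \cite{EG} reduced the case $r=1$ to polynomial equations. Solutions for all odd $n$ were recently obtained by Huang \cite{Hua} and by Gannon, Schopieray and Yadav \cite{GSY}, in parallel with the work of Radchenko and Wheeler on near-group categories \cite{RW}. These results in rank one are our input.

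In higher rank, the only irreducible case that we know in the literature is $W=A_2$, $n=1$. It appears in Liu's classification of compositions of two $A_4$ subfactors \cite{Liu}, and it is the dual even part of the 2D2 subfactor. Edie-Michell \cite{EM} classified the unitary fusion categories generated by several Fibonacci objects under a symmetry assumption, and found only products of the cases $A_1$ and $A_2$. Theorem \ref{main} shows that all Dynkin diagrams of type $ADE$ occur without that assumption. The ring (\ref{rules}) itself is a specialization of an algebra going back to Yokonuma \cite{Yok}.

The proof lifts to categories the classical construction of Hecke algebras by commuting left and right operators \cite[\S\S7.1--7.3]{Hum}. Commutation is replaced by a connection in the sense of Ocneanu \cite{Ocn}, and morphisms are maps which are flat for the connection, as in \cite{AH}. Flatness can be tested in rank at most two, so that no coherence relation of higher rank has to be checked. The weave calculus of \cite{CZ} suggested that the braid relations should require no new equation.

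Section \ref{preli} fixes notation and recalls the case of rank one. The quiver and its connection are defined in Section \ref{quiver}. Section \ref{parab} reduces flatness to parabolic subgroups, and Section \ref{braid} proves the braid relations. The category and its weak Hopf algebra are obtained in Section \ref{cat}, and the center is studied in Section \ref{center}. Section \ref{examples} contains examples, including categories with property (T), and Section \ref{concl} concludes.

\section{Preliminaries}\label{preli}

\subsection{Notations and conventions}

We work over $\mathbb C$ and follow \cite{EGNO} for tensor categories. From now on $K$ is any abelian group of odd order $n$, and $T,N,d,q$ are defined as above. Thus $d^2=nd+1$. The invariant form on $Q$ is given by $\langle\alpha_s,\alpha_s\rangle=2$ and $\langle\alpha_s,\alpha_t\rangle=2-m_{st}$ for $s\ne t$. An element $x=aw$ of $N$, with $a\in T$ and $w\in W$, is said to lie \textsl{over} $w$, and we put
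\[
p_s(x)=\tfrac12\langle a,\alpha_s\rangle\in K .
\]
Since $n$ is odd we have $T=K\alpha_s\oplus T^s$, where $T^s$ is the subgroup fixed by $s$, and $p_s$ is the first coordinate. For $J\subset S$ we put $N_J=T\rtimes W_J$.

We use two standard facts. Any two reduced words for an element of $W$ are related by braid moves (Matsumoto's theorem). Next, let $u$ have minimal length in $uW_J$ and let $s\in S$. By Deodhar's lemma \cite{Deo}, either $su$ has minimal length in a different coset, or $su=us'$ with $s'\in J$. In the latter case $u(\alpha_{s'})=\alpha_s$. Taking $J=\{t\}$, we see that if $sw\neq wt$, then
\begin{equation}\label{desc}
\ell(swt)-\ell(sw)=\ell(wt)-\ell(w),\qquad \ell(swt)-\ell(wt)=\ell(sw)-\ell(w).
\end{equation}

\subsection{The categories of rank one}

\begin{definition}
A \textsl{Haagerup--Izumi matrix} on $K$ is a complex matrix $(A_{g,h})_{g,h\in K}$ such that
\begin{gather}
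A_{g,h}=A_{h-g,-g}=A_{-h,g-h},\qquad \sum_hA_{h,0}=-d^{-1},\label{H1}\\
\sum_gA_{h+g,k}A_{k,g}=\delta_{h,0}-d^{-1}\delta_{k,0},\label{H2}\\
\begin{split}
\sum_{l,m}&A_{l,m}A_{l+g,h}A_{h+m,l+i}A_{i,k+m}\\
&=\delta_{k,g}A_{h-g,i-g}-d^{-1}\delta_{h,0}A_{i,k}-d^{-1}\delta_{i,0}A_{g,h}.
\end{split}\label{H3}
\end{gather}
\end{definition}

These are the equations of \cite{EG} with cube root of unity $\omega=1$. Consider the Leavitt algebra with generators $v,v',v_g,v_g'$ ($g\in K$) and relations
\[
v'v=1,\quad v_g'v_h=\delta_{g,h},\quad v'v_g=v'_gv=0,\quad vv'+\sum_gv_gv'_g=1 .
\]
Its endomorphisms form a strict monoidal category under composition. A morphism $\sigma\to\sigma'$ is an element $f$ with $f\sigma(\cdot)=\sigma'(\cdot)f$, and one has $\mathrm{id}_\rho\otimes f=\rho(f)$ and $f\otimes\mathrm{id}_\rho=f$.

\begin{theorem}[Izumi \cite{Izu}, Evans--Gannon \cite{EG}]\label{rankone}
Let $A$ be a Haagerup--Izumi matrix. The Leavitt algebra has endomorphisms $\theta_g$ and $\rho$ with $\theta_g(v)=v$, $\theta_g(v_h)=v_{h+2g}$ and
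\begin{align*}
\rho(v)&=d^{-1}v+d^{-1/2}\sum_gv_gv_g,\\
\rho(v_g)&=d^{-1/2}vv'_{-g}+v_{-g}vv'+\sum_{h,k}A_{h+g,k+g}v_hv_{g+h+k}v'_k .
\end{align*}
They satisfy $\theta_g\rho=\rho\theta_{-g}$ and $\rho^2(f)=vfv'+\sum_gv_g\,\theta_g\rho(f)\,v'_g$. The $\theta_g$ and $\theta_g\rho$ are the simple objects of a spherical fusion category $\mathcal I(A)$, in which $\rho$ has dimension $d$.
\end{theorem}

For $n=1$ the matrix $(-d^{-1})$ gives the Fibonacci category. Izumi \cite{Izu} found Hermitian solutions for $\mathbb Z/3$ and $\mathbb Z/5$. Existence for all odd $n$ is due to \cite{Hua,GSY}. Since the normalization $\omega=1$ matters to us, we deduce it from \cite{RW}.

\begin{proposition}\label{exist}
There is a Haagerup--Izumi matrix on $\mathbb Z/n$ for every odd $n$.
\end{proposition}

\pf Apply \cite[Theorem 2]{RW} to $\gamma=\left(\begin{smallmatrix}n^2+1&n\\ n&1\end{smallmatrix}\right)$. Its eta multiplier is $1$, by Dedekind's formula and the value $(n-1)(n-2)/12n$ of the Dedekind sum at $(1,n)$. The associated group is $K^2$, and in the coordinates $g=u_2-u_1$, $\xi=(u_1+u_2)/2$ its Gaussian is $\zeta^{g\xi}$, where $\zeta=e^{2\pi i/n}$. Write $\langle(g,\xi);(h,\eta)\rangle=\zeta^{g\eta+h\xi}$. The theorem provides a function $E=F_\gamma^+$ on $K^2$ such that $E$ and $E^*(g,\xi)=\zeta^{g\xi}E(-g,-\xi)$ satisfy
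\begin{gather*}
E(0)=d,\qquad E(u)E^*(u)=1+nd\,\delta_{u,0},\qquad \frac1n\sum_x\langle x;u\rangle E(x)=E^*(u),\\
\frac1n\sum_x\langle x;u\rangle E(x)E^*(x+u')=E(u+u')E^*(u)E^*(u')-n^2d\,\delta_{u,0}\delta_{u',0}.
\end{gather*}
(The case $u=u'=0$ of the last formula follows from the first two.)

Define $A$ by $E(g,\xi)=\sum_hA_{h,g}\zeta^{-h\xi}$. The third formula reads $E^*(g,\xi)=\sum_hA_{g,h}\zeta^{h\xi}$, and comparison with the definition of $E^*$ gives the symmetry in (\ref{H1}). Comparing Fourier coefficients in the other formulas gives the rest of (\ref{H1}) and (\ref{H2}), with $d$ in place of $-d^{-1}$, together with
\[
\sum_mA_{m,g+h}A_{g,m+k}A_{h,m+l}=A_{g+l,k}A_{h+k,l}+d\,\delta_{g,0}\delta_{h,0}.
\]
By this identity and the symmetry,
\[
\sum_mA_{l,m}A_{h+m,l+i}A_{i,k+m}=A_{h,l+k}A_{i-h,k-h}+d\,\delta_{l,0}\delta_{i,0}.
\]
Multiplying by $A_{l+g,h}$ and summing over $l$ gives (\ref{H3}), again with $d$ in place of $-d^{-1}$. Finally apply to $A$ an automorphism of $\mathbb C$ sending $d$ to its conjugate $-d^{-1}$. \epf

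\section{The quiver and its connection}\label{quiver}

We fix a Haagerup--Izumi matrix $A$ on $K$. For $g,h\in K$ let $M^{g,h}$ be the symmetric matrix indexed by $K$ if $g\ne0$, and by $K\sqcup\{*\}$ if $g=0$, with entries
\[
M^{g,h}_{j,j'}=A_{j+j'-h,\,g},\qquad M^{0,h}_{j,*}=M^{0,h}_{*,j}=d^{-1/2},\qquad M^{0,h}_{*,*}=d^{-1}.
\]

\begin{lemma}\label{inverse}
The inverse of $M^{g,h}$ is $M^{-g,g+h}$. If $A$ is Hermitian, then $M^{g,h}$ is unitary.
\end{lemma}

\pf By (\ref{H1}), $M^{-g,g+h}_{j,j'}=A_{g,\,j+j'-h}$, so this matrix is the adjoint of $M^{g,h}$ when $A$ is Hermitian. The entries of the product indexed by $K\times K$ are given by (\ref{H2}). If $g=0$, the mixed entries vanish because $\sum_jA_{j,0}=\sum_jA_{0,j}=-d^{-1}$, and the last entry is $nd^{-1}+d^{-2}=1$. \epf

A \textsl{letter} is an element of $S\sqcup T$. For each letter we define \textsl{right edges} on the vertex set $N$. For $a\in T$ they are the edges $x\to xa$. For $s\in S$ they are
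\[
x\to xs\quad\text{for all }x,\qquad\qquad x\to x(k\alpha_s)\quad\text{for }k\in K\text{ and }\ell(xs)<\ell(x).
\]
The edges of the second kind are called \textsl{horizontal}. The factor $a$, $s$ or $k\alpha_s$ is the \textsl{multiplier} of the edge. \textsl{Left edges} are defined in the same way by multiplication on the left, with horizontal $s$-edges at $x$ when $\ell(sx)<\ell(x)$.

For a word $\beta$ in the letters, let $R_\beta$ (resp. $L_\beta$) be the vector space with basis the paths of right (resp. left) edges whose letters, in the order travelled, spell $\beta$. These spaces are graded by origin and end, so they are bimodules over the algebra $B$ of finitely supported functions on $N$. Tensor products are taken over $B$. Thus $R_\beta\otimes R_{\beta'}=R_{\beta\beta'}$ and $R_\emptyset=L_\emptyset=B$.

For letters $\lambda,\mu$ we define a bimodule isomorphism
\[
c:R_\mu\otimes L_\lambda\longrightarrow L_\lambda\otimes R_\mu .
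\]
It takes a path $x\to y\to z$ to a combination of paths $x\to y'\to z$. Let $x$ lie over $w$. There are two cases.

\medskip\noindent\textsl{The free case}: one of the letters is in $T$, or $(\lambda,\mu)=(s,t)$ with $sw\neq wt$. Then $c$ exchanges the two edges and keeps their multipliers:
\[
c(x\to xm\to m'xm)=(x\to m'x\to m'xm).
\]
By (\ref{desc}) this is a bijection between the two sets of paths.

\medskip\noindent\textsl{The degenerate case}: $(\lambda,\mu)=(s,t)$ with $sw=wt$. All the vertices involved lie over $w$ or $sw$ and have the same component in $T^s$. Call them \textsl{low} or \textsl{high} according to their length. A non-horizontal right edge preserves $p_s$, a non-horizontal left edge changes its sign, and any two of the high vertices are joined by a horizontal edge of each kind. Hence if $x$ or $z$ is low, there is either no path or exactly one path on each side, and $c$ matches these paths. If $x$ and $z$ are high, put $g=p_s(x)+p_s(z)$. The middle vertex is either high, and labelled by its coordinate $p_s\in K$, or low. The latter occurs exactly when $g=0$ and is labelled $*$. In these labels, $c$ is the matrix $M^{g,0}$.

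\medskip
Composing these maps gives isomorphisms $c:R_\beta\otimes L_\sigma\to L_\sigma\otimes R_\beta$ for all words, and hence for finite direct sums of words.

\begin{definition}
Let $f$ be a bimodule map between finite direct sums of spaces $R_\beta$. We call $f$ \textsl{flat} if $c(f\otimes1)=(1\otimes f)c$ for every $L_\lambda$. Likewise, a map $f$ between sums of spaces $L_\sigma$ is flat if $c(1\otimes f)=(f\otimes 1)c$ for every $R_\mu$.
\end{definition}

Flat maps are closed under linear combinations, composition, inverses and tensor products. The condition for a letter $a\in T$ says that $f$ commutes with translation by $a$, on the left for right paths and on the right for left paths.

\section{Reduction to parabolic subgroups}\label{parab}

For $J\subset S$ the definitions of Section \ref{quiver} also make sense on $N_J$, with letters in $J\sqcup T$.

\begin{lemma}\label{extend}
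Every flat map on $N_J$ extends to a flat map on $N$. The extension is linear and respects identities, composition and tensor products.
\end{lemma}

\pf Let $f$ be a flat map of right paths on $N_J$. The group $N$ is the disjoint union of the cosets $uN_J$ with $u$ of minimal length in $uW_J$. Since $\ell(ux)=\ell(u)+\ell(x)$ for $x\in N_J$, left translation by $u$ identifies the right paths in $N_J$ with those in $uN_J$ having letters in $J\sqcup T$. Use it to define $f$ on $uN_J$. Only flatness needs proof. The extension commutes with left translation by $T$, because $T$ is normal. Let $s\in S$, consider paths starting in $uN_J$, and apply Deodhar's lemma.

Suppose that $su$ is minimal in a different coset. Then all crossings with $L_s$ are free. So $c$ moves a left edge with multiplier $m'$ past a right path by translating that path by $m'$. The extension commutes with this translation: for $m'\in T$ we have just seen it, and for $m'=s$ it holds by definition.

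Suppose that $su=us'$ with $s'\in J$. Then $u(\alpha_{s'})=\alpha_s$, so translation by $u$ carries the left $s'$-edges of $N_J$ to the left $s$-edges of $uN_J$. It preserves free and degenerate crossings, low and high vertices, and satisfies $p_s(ux)=p_{s'}(x)$. Hence it commutes with $c$, and the required identity is the one for $L_{s'}$ on $N_J$.

For maps of left paths, use the cosets $N_Ju$ and right translations, which leave all the coordinates $p_s$ unchanged. \epf

\begin{proposition}\label{local}
For $s\in S$ and $a,b\in T$ there are flat isomorphisms
\begin{gather}
R_0\cong B,\qquad R_a\otimes R_b\cong R_{a+b},\qquad R_s\otimes R_a\cong R_{s(a)}\otimes R_s,\label{R1}\\
R_s\otimes R_s\cong B\oplus\bigoplus_{k\in K}R_{k\alpha_s}\otimes R_s,\label{R2}\\
L_a\otimes L_s\cong L_s\otimes L_{s(a)},\qquad L_s\otimes L_s\cong B\oplus\bigoplus_{k\in K}L_s\otimes L_{k\alpha_s}.\label{L}
\end{gather}
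Moreover $R_s$ is self-dual, with flat evaluation and coevaluation.
\end{proposition}

\pf By Lemma \ref{extend} we may work on $N_{\{s\}}$. This is the set of simple objects of $\calc_s=\Vect_{T^s}\boxtimes\mathcal I(A)$, with $k\alpha_s$ corresponding to $\theta_k$ and $s$ to $\rho$. For $X\in\calc_s$ define bimodules
\[
\Phi(X)_{xy}=\Hom(y,x\otimes X),\qquad\Psi(X)_{xy}=\Hom(y,X\otimes x).
\]
By semisimplicity, $\Phi(X)\otimes\Phi(Y)=\Phi(X\otimes Y)$ and $\Psi(X)\otimes\Psi(Y)=\Psi(Y\otimes X)$, and there are isomorphisms
\begin{equation}\label{assoc}
(\Phi(X)\otimes\Psi(Y))_{xz}\cong\Hom(z,Y\otimes x\otimes X)\cong(\Psi(Y)\otimes\Phi(X))_{xz}.
\end{equation}
These are natural and compatible with tensor products in $X$ and in $Y$. It therefore suffices to identify $\Phi(\lambda)$ with $R_\lambda$ and $\Psi(\lambda)$ with $L_\lambda$ in such a way that (\ref{assoc}) becomes $c$. Indeed, $\Phi$ and $\Psi$ then take all morphisms of $\calc_s$ to flat maps, and the assertions hold in $\calc_s$.

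The factor $\Vect_{T^s}$ plays no role. Represent by the identity every edge with letter in $T$ and every $s$-edge leaving a low vertex. Represent an edge from a high vertex to a low one by $v$. Represent the horizontal edge $\theta_i\rho\to\theta_j\rho$ by $v_{i+j}$ if it is a right edge, and by $v_{j-i}$ if it is a left edge. These choices are invariant under the relevant translations, since $\theta_g(v_{i+j})=v_{(i+g)+(j+g)}$. So (\ref{assoc}) agrees with $c$ when a letter is in $T$.

For two letters $s$, a right edge $f$ followed by a left edge $f'$ gives $\rho(f)f'$, while a left edge $f'$ followed by a right edge $f$ gives $f'f$. If the origin is a low vertex $\theta_i$, both paths to a given end give the same element, $v$ or $v_{k-i}$. If the origin is $\theta_i\rho$, Theorem \ref{rankone} gives
\begin{align*}
\rho(v_{i+j})v&=v_{-j-i}v,\\
\rho(v)&=d^{-1}v+d^{-1/2}\sum_{j'}v_{j'-i}v_{j'-i},\\
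\rho(v_{i+j})v_{k-j}&=d^{-1/2}\delta_{i+k,0}\,v+\sum_{j'}A_{j+j',i+k}\,v_{j'-i}v_{j'+k}.
\end{align*}
The first line is the rule for a low end. The other two are the columns of $M^{i+k,0}$ for the end $\theta_k\rho$. \epf

\section{The braid relations}\label{braid}

Let $f:R_\beta\to R_{\beta'}$ be a bimodule map and let $L$ be a sum of spaces $L_\sigma$. We say that $f$ is \textsl{$L$-flat at $x$} if $c(f\otimes1)=(1\otimes f)c$ on the paths of $R_\beta\otimes L$ starting at $x$. This property is unchanged by a flat isomorphism $L\cong L'$. Since $c$ is invertible, we also have the following principle.
\begin{itemize}
\item[(P)] Suppose that $f$ is $L_\lambda$-flat at $x$. Then $f$ is $(L_\lambda\otimes L)$-flat at $x$ if and only if it is $L$-flat at the end of every left $\lambda$-edge starting at $x$.
\end{itemize}

\begin{lemma}\label{ascend}
Suppose that $f$ commutes with left translation by $T$, and is $L_s$-flat at $w$ whenever $w\in W$, $s\in S$ and $\ell(sw)>\ell(w)$. Then $f$ is flat.
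\end{lemma}

\pf Let $f$ be $L_s$-flat at $x$. By (P) it is $(L_s\otimes L_a)$-flat at $x$ for all $a\in T$. By (\ref{L}) it is then $(L_a\otimes L_s)$-flat and $(L_s\otimes L_s)$-flat at $x$. By (P) again it is $L_s$-flat at $ax$ and at $sx$. Every vertex has the form $aw$ or $saw$ with $\ell(sw)>\ell(w)$. \epf

\begin{proposition}\label{braidrel}
There are flat isomorphisms
\[
R_s\otimes R_t\cong R_t\otimes R_s\quad(m_{st}=2),\qquad R_s\otimes R_t\otimes R_s\cong R_t\otimes R_s\otimes R_t\quad(m_{st}=3).
\]
\end{proposition}

\pf By Lemma \ref{extend} we may work on $N_J$ with $J=\{s_1,s_2\}$, where Lemma \ref{ascend} applies equally. Let $w_0$ be the longest element of $W_J$ and let $\beta,\beta'$ be its reduced words. Starting at the vertex $1$ there is a single left path and a single right path of each of these types, and they all end at $w_0$.

We define $f:R_\beta\to R_{\beta'}$ through its restrictions $f_x$ to the paths starting at $x$. Let $f_1$ match the two right paths. If $\ell(sw)>\ell(w)$, only one left $s$-edge leaves $w$, so $L_s$-flatness at $w$ is the equation $f_{sw}=c(f_w\otimes1)c^{-1}$. This determines an invertible $f_w$ for each $w\neq w_0$, and gives two candidates for $f_{w_0}$. If they agree, we extend $f$ by left translation by $T$ and conclude by Lemma \ref{ascend}.

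For $\sigma,\tau\in\{\beta,\beta'\}$, the restriction of $c:R_\tau\otimes L_\sigma\to L_\sigma\otimes R_\tau$ to paths starting at $1$ is an isomorphism $Z_{\sigma,\tau}$ from the span of the left $\sigma$-paths starting at $w_0$ to that of the right $\tau$-paths starting at $w_0$. What remains to be proved is
\begin{equation}\label{square}
Z_{\beta,\beta'}Z_{\beta,\beta}^{-1}=Z_{\beta',\beta'}Z_{\beta',\beta}^{-1}.
\end{equation}
We check this separately for each end $z$. The map $Z_{\sigma,\tau}$ is computed on a square array of vertices $x_{ij}$, where $i$ counts left edges and $j$ counts right edges. The crossing $(i,j)$ has origin $x_{i-1,j-1}$, left letter $\sigma_i$ and right letter $\tau_j$. Call a crossing \textsl{trivial} if it is free, or if its origin or end is low. A trivial crossing replaces a path by a single path, with coefficient $1$.

Let $m_{st}=2$. A path starting at $w_0$ is determined by its type and its end. A crossing is degenerate only when its two letters agree. Its origin then involves only the other letter, so it is low. All the maps $Z_{\sigma,\tau}$ thus have $1\times1$ blocks equal to $1$, and (\ref{square}) holds.

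Let $m_{st}=3$, $\beta=121$ and $\beta'=212$. Write $(g,h)$ for $g\alpha_{s_1}+h\alpha_{s_2}$, so that $s_1$ acts by $(g,h)\mapsto(h-g,h)$ and $s_2$ by $(g,h)\mapsto(g,g-h)$. Write H for a horizontal edge and D for any other. The left $121$-paths starting at $w_0$ are as follows:
\[
\begin{array}{c|ccccccc}
\text{pattern}&\mathrm{HHH}&\mathrm{DHD}&\mathrm{HHD}&\mathrm{HDH}&\mathrm{HDD}&\mathrm{DDH}&\mathrm{DDD}\\ \hline
\text{end over}&w_0&w_0&s_2s_1&s_1s_2&s_2&s_1&1
\end{array}
\]
In the last five patterns the end determines the path, because two non-proportional roots of $A_2$ form a basis of its root lattice. So if $z$ is not over $w_0$, the blocks of the four isomorphisms have size at most one. If $z=(g,h)w_0$, then for each of the four kinds of paths, a path HHH to $z$ is determined by the end $(k,0)w_0$ or $(0,k)w_0$ of its first edge. Here $k\in K$ is arbitrary and serves as its label. There is one further path, of pattern DHD, exactly when $g=h$. We label it $*$.

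\medskip\noindent\textsl{The map $Z_{121,121}$.} The crossing $(1,1)$ has a low origin, and the other crossings of the first row and column are free. There are two possibilities for $x_{11}$.

If $x_{11}=1$, then $x_{12}=x_{21}=s_2$, $x_{13}=s_2s_1$ and $x_{31}=s_1s_2$. The crossing $(2,2)$ has a low origin, while $(2,3)$ and $(3,2)$ are free. The origin of $(3,3)$ is either $1$, which is low, or lies over $s_2$, and then the crossing is free.

If $x_{11}=(k,0)s_1$, then $x_{13}=(k,0)w_0$ and $x_{31}=s_1s_2x_{11}=(0,k)w_0$. The crossing $(2,2)$ is free. The crossings $(2,3)$ and $(3,2)$ have low origins, over $s_1s_2$ and $s_2s_1$. The crossing $(3,3)$ has its origin over $w_0$ and is free.

All crossings are therefore trivial, and the values of $x_{13}$ and $x_{31}$ show that the labels are preserved. So every block of $Z_{121,121}$ is an identity matrix. Exchanging $1$ and $2$ gives the same for $Z_{212,212}$.

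\medskip\noindent\textsl{The map $Z_{121,212}$.} Here $x_{11}=s_1s_2$ and $x_{12}=x_{21}=w_0$. The crossings $(1,3)$, $(2,2)$, $(3,1)$ have low origins, and $(1,1)$, $(1,2)$, $(2,1)$, $(2,3)$, $(3,2)$ are free. There remains $(3,3)$, whose letters are $(s_1,s_2)$ and whose origin is $s_1s_2$ or $(0,h)w_0$. In the first case it is free and $z$ is not over $w_0$. In the second case it is degenerate, and it is trivial unless $z$ is over $w_0$. Hence the blocks with $z$ not over $w_0$ equal $1$.

Let $z=(g,h)w_0$, so that $x_{22}=(0,h)w_0$. Since $(2,3)$ and $(3,2)$ are free, the left path labelled $k$ corresponds to $x_{23}=(k,h)w_0$, the right path labelled $k'$ corresponds to $x_{32}=(k',h)w_0$, and the labels $*$ correspond to low vertices. The coordinate $p_{s_1}$ takes at $x_{22},x_{23},x_{32},z$ the values
\[
-h/2,\qquad k-h/2,\qquad k'-h/2,\qquad g-h/2 .
\]
The block of $Z_{121,212}$ at $z$ is therefore $M^{g-h,h}$. Exchanging $1$ and $2$, the block of $Z_{212,121}$ at $z$ is $M^{h-g,g}$, and its other blocks equal $1$. These two matrices are inverse to each other by Lemma \ref{inverse}, which proves (\ref{square}). \epf

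\section{The category $\calc(W,A)$ and the algebra $\calh(W,A)$}\label{cat}

Let $\calc(W,A)$ be the monoidal category whose objects are the finite direct sums of spaces $R_\beta$ and whose morphisms are the flat maps. For $x=aw\in N$ choose a reduced word $\beta$ for $w$ and put $V_x=R_a\otimes R_\beta$. By Proposition \ref{braidrel} and Matsumoto's theorem, its isomorphism class does not depend on $\beta$.

\begin{theorem}\label{catthm}
The category $\calc(W,A)$ is semisimple and rigid. Its simple objects are the $V_x$, and they obey the fusion rules of Theorem \ref{main}. It is unitary if $A$ is Hermitian. If $W$ is finite, it is a pseudo-unitary fusion category of dimension
\begin{equation}\label{dim}
D=n^r\sum_{w\in W}q^{\ell(w)}=d^{-r}\prod_{i=1}^r(q^{e_i}-1).
\end{equation}
\end{theorem}

\pf If a flat map $f$ satisfies $f_x=0$, then invertibility of $c$ gives $f_y=0$ for each left edge $x\to y$. Every vertex can be reached from $1$ by left edges, so $f$ is determined by $f_1$. Now $V_x$ contains exactly one path starting at $1$, and that path ends at $x$. Hence $\Hom(V_x,V_y)=0$ for $x\ne y$, and $\Hom(V_x,V_x)=\mathbb C$.

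The rule for $V_x\otimes V_a$ follows from (\ref{R1}). The first case of (\ref{rules}) holds by definition. In the second case $V_x\cong V_{xs}\otimes R_s$, and we apply (\ref{R2}). By induction every $R_\beta$ is isomorphic to a direct sum of objects $V_x$. This proves semisimplicity. The generators $R_\lambda$ have duals by Proposition \ref{local}, so all objects do.

Let $A$ be Hermitian and declare the paths orthonormal. Then $c$ is unitary by Lemma \ref{inverse}, so the adjoint of a flat map is flat. Since $f\mapsto f_1$ is a faithful $*$-functor to finite-dimensional Hilbert spaces, we obtain a rigid $C^*$-tensor category.

Let $W$ be finite. The fusion rules give $\FP V_x=d^{\ell(x)}$. The squared norm \cite[\S7.21]{EGNO} of $V_s$ is that of $\rho$, namely $d^2$, and squared norms are multiplicative on tensor products which are simple. So the global dimension and the Frobenius--Perron dimension both equal $\sum_xq^{\ell(x)}$. The product formula follows from the factorization of the Poincar\'e polynomial \cite[\S3.15]{Hum} and $q-1=nd$. \epf

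We now describe this category in the manner of \cite{BDV}. Let $W$ be finite. Hayashi's face algebra of the quiver has a basis $u^\pi_{\pi'}$ indexed by pairs of right paths spelling the same word. The product concatenates upper and lower paths, and is zero when this is impossible. The coproduct is $\Delta(u^\pi_{\pi'})=\sum_\kappa u^\pi_\kappa\otimes u^\kappa_{\pi'}$. A bimodule map $f:R_\beta\to R_{\beta'}$ is \textsl{preserved} in a quotient algebra if
\begin{equation}\label{pres}
\sum_\kappa f^\pi_\kappa\,u^\kappa_{\pi'}=\sum_\kappa u^\pi_\kappa\,f^\kappa_{\pi'} .
\end{equation}
When $\beta'$ is empty, $f$ is a multilinear form. For a quiver with one vertex, (\ref{pres}) is then the invariance relation of \cite{BDV}.

Let $\calh(W,A)$ be the universal quotient preserving the flat forms of degree at most $6$ and the flat maps $B\to R_\lambda\otimes R_\mu$. These span a finite-dimensional space, so $\calh(W,A)$ is finitely presented.

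\begin{proposition}\label{weak}
The algebra $\calh(W,A)$ is a finite-dimensional cosemisimple weak Hopf algebra, and its category of finite-dimensional comodules is $\calc(W,A)$.
\end{proposition}

\pf The preserved maps are closed under linear combinations, composition, inverses and tensor products, and they include the evaluations and coevaluations of the generators. By duality, each component of the isomorphisms (\ref{R1}), (\ref{R2}) and of those in Proposition \ref{braidrel} comes from a flat form of degree at most $6$, so it is preserved. These isomorphisms decompose every word into objects $V_x$. Hence every flat map is preserved.

The relations (\ref{pres}) for all flat $f$ span an ideal, since flat maps may be tensored with identities. Thus $\calh(W,A)$ is the coend $\bigoplus_{x\in N}\mathrm{End}_{\mathbb C}(V_x)^*$ of the inclusion of $\calc(W,A)$ into $B$-bimodules. The coend of a faithful exact monoidal functor from a fusion category to $B$-bimodules is a weak Hopf algebra having that category as its comodules \cite{Hay,Ost1}. \epf

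\section{The Drinfeld center}\label{center}

In this section $W$ is finite and irreducible, and $\calc=\calc(W,A)$. Being pseudo-unitary, $\calc$ has a spherical structure with positive dimensions, and its center $\calz(\calc)$ is modular \cite[\S\S8.20, 9.5]{EGNO}.

\begin{theorem}\label{simple}
Assume that $(r,n)\ne(1,1)$ and that $n$ is prime to the determinant of the Cartan matrix. Then the only fusion subcategories of $\calz(\calc)$ are $\Vect$ and $\calz(\calc)$.
\end{theorem}

\pf Let $\cald\neq\Vect$ be a fusion subcategory of $\calz(\calc)$, and let $\calc'$ be the fusion subcategory of $\calc$ generated by its underlying objects. We first show that $\calc'=\calc$.

Put $J=\{s\in S: V_s\in\calc'\}$. If $V_x\in\calc'$ and $\ell(xs)<\ell(x)$, then $V_x^*\otimes V_x$ contains $V_s\otimes V_s$, and hence $V_s$. So $s\in J$ and $V_{xs}\in\calc'$. By induction $x\in N_J$. It follows that $J$ is exactly the set of simple reflections occurring in the simple summands of objects of $\cald$.

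Let $s\notin J$, and let $V_x$, with $x$ over $w$, be a summand of $X\in\cald$. From $V_s\otimes X\cong X\otimes V_s$ we get $sw=w's$ for some $w'\in W_J$. Consider the following property of a word: $s$ occurs once, and commutes with all the letters before it. It is preserved by braid moves, and it holds for a reduced word of $sw$ beginning with $s$. Hence $s$ commutes with all the letters of $w'$, and $w'=w$. So $J$ commutes with $S\setminus J$, and irreducibility gives $J=S$ or $J=\emptyset$. The $V_s$ generate $\calc$, so it remains to exclude $J=\emptyset$.

In that case each $X\in\cald$ is a sum of isotypic components $X_a$ with $a\in T$. Its half-braiding maps $X_a\otimes V_s$ onto $V_s\otimes X_{s(a)}$. It therefore maps $X_a\otimes V_s^{\otimes2}$ onto $V_s^{\otimes2}\otimes X_a$. Naturality for the inclusion $V_s\subset V_s^{\otimes 2}$ forces $s(a)=a$ whenever $X_a\neq0$. The hypothesis on the Cartan matrix gives $a=0$, so $X$ is a multiple of the unit. Its half-braiding with $V_s$ is then an invertible matrix equal to its square, hence the identity. Thus $\cald=\Vect$, a contradiction.

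So the forgetful functor $\cald\to\calc$ is surjective. This implies $\FP\cald\geq D$, with equality only if the functor is an equivalence \cite[\S6.3]{EGNO}. Equality is impossible, since $\cald$ is braided and the ring (\ref{rules}) is noncommutative for $(r,n)\neq(1,1)$. Thus every nontrivial fusion subcategory of $\calz(\calc)$ has dimension greater than $D$. The dimensions of $\cald$ and of its centralizer have product $D^2$ \cite[\S8.21]{EGNO}. Hence the centralizer is $\Vect$, and $\cald=\calz(\calc)$. \epf

Under these hypotheses $\calc$ is not Morita equivalent to a braided category, nor to a nontrivial Deligne product, graded extension or equivariantization. Each of these would give a nontrivial proper subcategory of the center.

\begin{proposition}\label{notquad}
If $W$ has more than $30$ roots, then no quadratic category has Frobenius--Perron dimension $D$. In particular $\calc$ is not Morita equivalent to one.
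\end{proposition}

\pf Let $2l$ be the number of roots, and let a prime denote conjugation in $\mathbb Q(d)$. Since $q'=q^{-1}$, formula (\ref{dim}) gives $D/D'=q^l$.

Consider a quadratic category of dimension $D$ with group of invertible objects $G$. Let $X$ be a non-invertible simple object, with stabilizer $G_0$ and dimension $\xi$. Decomposing $X\otimes X^*$ gives $\xi^2=|G_0|+k\xi$ for an integer $k$, and we have $D=|G|(1+\eta)$ with $\eta=\xi^2/|G_0|$. As $D$ is irrational, $\xi$ is an irrational element of $\mathbb Q(d)$ and $\xi\xi'=-|G_0|$. So $\eta'=\eta^{-1}$ and $\eta=D/D'=q^l$. Therefore $1+q^l$ divides $D$.

The primitive divisor theorem \cite{BHV} applies to the Lehmer pair $(d,d^{-1})$ in every index greater than $30$. It gives a prime ideal modulo which $q$ has order exactly $2l$. This ideal divides $1+q^l$. It divides no factor $q^{e_i}-1$ of $D$, because $e_i<2l$. This is a contradiction. \epf

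Theorem \ref{main} follows from Theorems \ref{catthm} and \ref{simple} and Propositions \ref{weak} and \ref{notquad}. One takes for $A$ a Hermitian solution when $n\leq5$, and the solution of Proposition \ref{exist} otherwise.

\section{Examples}\label{examples}

\subsection{Example 1: the analogues of $SL(m)$}

Let $W=S_m$ and $K=\mathbb Z/n$. Then $N$ is the complex reflection group $G(n,n,m)$. The category has $n^{m-1}m!$ simple objects and dimension
\[
d^{1-m}(q^2-1)(q^3-1)\cdots(q^m-1).
\]
Up to a unit, this is the formula for the order of $SL(m,\mathbb F_q)$. For $n=3$ we obtain an increasing sequence of unitary fusion categories which begins with the Haagerup category. For $n=1$ the Grothendieck ring is the Hecke ring of $S_m$ with relation $V_s^2=1+V_s$, and the category is generated by $m-1$ Fibonacci objects.

The analogy extends to character degrees, in all types. Recall that the generic degree $D_\chi$ of an irreducible character $\chi$ of $W$ is the polynomial giving the degree of the corresponding unipotent character of the finite Chevalley group \cite{GP}.

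\begin{proposition}
Let $W$ be finite. For each irreducible character $\chi$ of $W$, the center of $\calc(W,A)$ has a simple object of dimension $D_\chi(q)$.
\end{proposition}

\pf By \cite[Theorem 2.13]{Ost2}, an irreducible representation $E$ of the Grothendieck algebra gives a simple object of the center of dimension $D/f_E$. Here $f_E$ is the scalar by which $\sum_x\mathrm{tr}_E(V_x)V_x^*$ acts on $E$. Setting $V_a=1$ for $a\in T$ maps the Grothendieck algebra onto the Hecke algebra with parameter $q$, whose standard generators are the $dV_s$. For the representation attached to $\chi$ we get $f_E=n^rc_\chi(q)$, where $c_\chi$ is the Schur element. Now use (\ref{dim}) and $D_\chi(q)=c_\chi(q)^{-1}\sum_wq^{\ell(w)}$. \epf

\subsection{Example 2: affine Weyl groups}

For infinite $W$ we obtain infinite categories, which share the rigidity of $p$-adic groups of higher rank. We use property (T) in the sense of Popa and Vaes \cite{PV}, and the angle method of Dymara and Januszkiewicz \cite{DJ}.

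\begin{proposition}
Let $A$ be Hermitian, and suppose that the largest eigenvalue $\lambda$ of the adjacency matrix of the Coxeter graph is less than $\sqrt{n^2+4}$. Then $\calc(W,A)$ has property (T). This applies to the types $\tilde A_k$ ($k\geq2$), $\tilde D_k$ and $\tilde E_k$, for which $\lambda=2$.
\end{proposition}

\pf It suffices to show that any $*$-representation of the fusion algebra with almost invariant vectors has a nonzero invariant vector. The average of the $V_a$, $a\in T$, is a central projection, so we may assume that $T$ acts trivially.

Put $\epsilon=(d+d^{-1})^{-1}=(n^2+4)^{-1/2}$. The operators $P_s=\epsilon(d-V_s)$ are projections, and the invariant vectors form the kernel of $H=\sum_sP_s$. If $m_{st}=2$, then $P_sP_t\geq0$. If $m_{st}=3$, the braid relation reads
\[
P_sP_tP_s-\epsilon^2P_s=P_tP_sP_t-\epsilon^2P_t .
\]
This operator is self-adjoint with range inside both ranges, so it equals $(1-\epsilon^2)P_s\wedge P_t$. Hence $\|P_sP_t-P_s\wedge P_t\|\leq\epsilon$, and $\operatorname{Re}\langle P_s\xi,P_t\xi\rangle\geq-\epsilon\|P_s\xi\|\,\|P_t\xi\|$. Summing over $s$ and $t$ gives $H^2\geq(1-\epsilon\lambda)H$. So the spectrum of $H$ does not meet the interval $(0,1-\epsilon\lambda)$, and the claim follows. \epf

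\section{Conclusion: finite quantum groupoids of Lie type}\label{concl}

The Fibonacci and Haagerup--Izumi categories behave like the group $SL(2,\mathbb F_q)$: copies of any one of them can be assembled along a Dynkin diagram. The resulting category has a Bruhat decomposition, and its dimension is given by Chevalley's order formula. Its center displays the unipotent degrees, and is simple under the hypotheses of Theorem \ref{simple}. We therefore regard $\calh(W,A)$ as the algebra of functions on a finite quantum groupoid of Lie type. The passage from Hopf algebras to weak Hopf algebras cannot be avoided here, since $V_s$ has irrational dimension.

Several questions are left open. We prove unitarity only when a Hermitian Haagerup--Izumi matrix is available, though then in every rank. We have not treated groups $K$ of even order, near-group categories as input, or multiply laced diagrams. Nor have we computed the modular data of the centers.

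\end{document}
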